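\documentclass[11pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\hf}{{\hat f}}
\newcommand{\hx}{{\hat x}}
\newcommand{\hV}{{\hat V}}

\title[Periodic maximizing measures for expanding maps]
{Periodic maximizing measures for expanding maps in every dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold of any dimension and let $2\le r\le\infty$.
We prove that for an open and dense set of $C^r$ expanding maps of $M$,
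the top Lyapunov exponent is maximized by a single invariant probability,
which sits on a periodic orbit. The same holds for the maximum of the sum
of the $j$ largest exponents and for the minimum of the sum of the $j$
smallest. No domination, bunching or conformality is assumed. Contreras,
Lopes and Thieullen obtained such a theorem for the circle, in the
$C^{1+\alpha}$ topology.

On a subshift of finite type, we show that the maximizing measure of every
$\alpha$-H\"older function becomes periodic after a perturbation which is
small in the $2\alpha$-H\"older norm. The factor $2$ cannot be replaced by
an arbitrarily large one.
\end{abstract}

\maketitle

\section*{Introduction.}

Consider a transitive one-sided subshift of finite type
$\s:\Sigma^+\to\Sigma^+$, with $\dist(x,y)=e^{-n}$ when $x$ and $y$ first
differ at the place $n$. For $\alpha>0$ let $C^\alpha$ be the Banach space
of $\alpha$-H\"older functions on $\Sigma^+$. Write $\nu(A)=\int A\,d\nu$,
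and let $m(A)$ be the maximum of $\nu(A)$ over the invariant probabilities.
Those which attain it are the \emph{maximizing measures}. We call
$A\in C^\alpha$ \emph{locked} if one periodic orbit carries the only
maximizing measure of every function in a $C^\alpha$-neighbourhood of $A$.

Contreras, Lopes and Thieullen \cite[theorem B]{CLT} showed that the
maximizing measure of $A\in C^\alpha$ can be made periodic by a
$C^\beta$-small perturbation when $\beta<\alpha$. Contreras \cite{Co}
reached $\beta=\alpha$; see also \cite{HLMXZ}. Hao, Koval and Li
\cite{HKL} recently proved that the locked functions are also
\emph{prevalent}: some compactly supported probability gives full measure
to every translate of this set. Our first result allows perturbations much
smoother than $A$. It includes $\beta=2\alpha$, since
$\sqrt[3]{12}>2.28$.

\begin{ThmA}\quad
\begin{itemize}
\item[{\rm[1]}] Let $0<\alpha\le\beta<\sqrt[3]{12}\,\alpha$ and
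$A\in C^\alpha$. The set of $g\in C^\beta$ for which $A+g$ is locked is
open, dense and prevalent in $C^\beta$.
\item[{\rm[2]}] There is a constant $C_*$ with the following property. If
$\beta>C_*\alpha$, then on the full $2$-shift there is $A\in C^\alpha$ such
that $A+g$ has no periodic maximizing measure for any $C^\beta$-small $g$.
\end{itemize}
\end{ThmA}

\medskip
\noindent{\bf Expanding maps of manifolds.}
\medskip

Our main result concerns Lyapunov exponents. Let $M$ be a closed connected
manifold of dimension $d$, and let $\cF^r$ be the space of its $C^r$
expanding maps. For $0<\alpha<1$, let $\cF(\alpha+)$ be the closure of
$\cF^\infty$ in $\cF^{1+\alpha}$. Given an expanding map $f$ and an
invariant probability $\nu$, let $\lambda_1(\nu)\ge\dots\ge\lambda_d(\nu)$
be the integrated Lyapunov exponents, and put
$$
\chi_j=\lambda_1+\dots+\lambda_j,\qquad \chi_0=0 .
$$
Throughout, $\chi$ is one of the functions
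$$
\chi_j\quad(1\le j\le d)\qquad\text{or}\qquad
\chi_j-\chi_d\quad(0\le j<d).
$$
Thus we may maximize the top exponent, minimize the bottom one, or
maximize or minimize the growth of volume.

\begin{ThmB}
Let $2\le r\le\infty$ be an integer or infinity. There is an open and
dense subset of $\cF^r$ on which $\chi$ has a unique maximizing measure.
This measure is supported on a periodic orbit, and for all nearby maps it
is supported on the continuation of that orbit. The same holds in
$\cF(\alpha+)$.
\end{ThmB}

The density comes from an almost sure statement. Fix $f_0\in\cF^\infty$, a
metric in which $Df_0$ lengthens every nonzero vector, and an integer
$r\ge10$. Let $Y_1,Y_2,\dots$ be an orthonormal basis of eigenfields of
the connection Laplacian on $TM$, ordered by eigenvalue. Their $C^r$ norms
grow polynomially, so we can fix $q_0$ with
$\sum i^{-q_0}\|Y_i\|_{C^r}<\infty$. Give $\cT=[-1,1]^{\mathbb N}$ the
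product of the uniform probabilities. For a small $\e>0$ and $t\in\cT$,
put
\begin{equation}\label{E:ft}
f_t(x)=f_0\Big(\exp_x\Big(\e\sum_i t_i\,i^{-q_0}\,Y_i(x)\Big)\Big).
\end{equation}

\begin{ThmC}
For almost every $t\in\cT$, the maximum of $\chi$ over the
$f_t$-invariant probabilities is attained on a periodic orbit.
\end{ThmC}

The earlier results of this kind that we know are for the circle. There
the case $\cF(\alpha+)$, in degree two, is \cite[theorem B1]{CLT}.
Jenkinson and Morris \cite{JM} showed that the statement fails in the
$C^1$ topology, and conjectured it for $r\ge2$. Huang, Xu and Yang
\cite{HXY} proved it in the $C^{1+\alpha}$ and $C^2$ topologies. For higher
$r$, Gao and Shen \cite{GS} obtained generic zero entropy. Gao, Shen and
Zhang \cite{GSZ} proved typical periodicity for smooth functions over an
analytic or generic expanding circle map, the function being perturbed
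independently of the map.

For $d\ge2$ there are two obstacles. The function $\chi$ is in general not
the integral of a continuous potential. Also, the derivative cannot be
perturbed without moving the orbits. We remove the first obstacle with a
flag of extremal norms, which yields a maximizing minimal set $K$ with a
dominated splitting. For almost every $t$, all the periodic orbits very
close to $K$ must then have exactly the same word frequencies. This forces
$K$ to be linearly recurrent. If $K$ is infinite, it also forces $K$ to
contain certain cycles of words. On each cycle an alternating sum of the
potential nearly vanishes, and this has probability zero.

Several tools come from earlier work. Random series of perturbations were
used in \cite{BZ,GSZ,HKL}. The constancy of frequencies is close to the
uniform concentration principle of \cite{HKL}. Zero entropy is derived
from the theorem of Bressaud and Quas \cite{BQ}, following Morris
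\cite{Mo1}. Special words are handled as in \cite{Ca}, and
lemma~\ref{L:uniform} is a H\"older analogue of results in \cite{DL}.
Transversality between two inverse branches goes back to Tsujii \cite{Ts}
and is central in \cite{GS,GSZ}. Extremal norms are due to Barabanov
\cite{Ba}. They were used to produce dominated splittings by Morris
\cite{Mo2} and, for fiber-bunched cocycles, by Bochi and Garibaldi
\cite{BGa}.

We do not determine the best constant in theorem A. Theorem B leaves open
the analytic topology, the whole space $\cF^{1+\alpha}$ when $d\ge2$, and
hyperbolic diffeomorphisms.

Section \ref{RANDOM} contains two probabilistic lemmas, and section
\ref{RIGID} studies subshifts with constant frequencies. Theorem A is
proved in section \ref{SMOOTHER}. Sections \ref{LR} and \ref{DOMINATED}
treat dominated maximizing sets. Theorem C is proved in section
\ref{NORMS} and theorem B in section \ref{LOCK}. The letters $C$, $c$
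stand for positive constants which may change from line to line.

\section{Random perturbations.}\label{RANDOM}

A \emph{box} is a product of nondegenerate closed intervals with rational
endpoints, contained in $\cT$, in which all but finitely many factors are
$[-1,1]$. There are countably many boxes. Functions on a box are assumed
continuous, and $C^2$ in each variable. We write
$\partial_i=\partial/\partial t_i$.

\begin{Lemma}\label{L:quad}
Let $A_t$, for $t$ in a box, be continuous functions on a fixed compact
dynamical system. Suppose that $A_t$, $\partial_iA_t$ and
$\partial_i^2A_t$ are bounded uniformly in $t$ and $i$. Then for almost
every $t$ there is $C$ such that
$$
|(\mu-\nu)(\partial_iA_t)|\le C\,i^2\,\big(m(A_t)-\nu(A_t)\big)^{1/2}
$$
for every $i$, every maximizing measure $\mu$ of $A_t$ and every invariant
probability $\nu$.
\end{Lemma}

\begin{proof}
Freeze all the variables but $t_i$, and let $\varphi(t_i)=m(A_t)$. The
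function $\varphi(t_i)+Ct_i^2$ is convex, and its second derivative is a
measure $\eta$ of mass at most $C$. By the Hardy--Littlewood maximal
inequality, outside a set of probability $C/(Di^2)$ we have
$\eta[t_i-u,t_i+u]\le Di^2u$ for all $u>0$, and $t_i$ is at distance at
least $1/(Di^2)$ from the ends of its interval. Summing over $i$ and
letting $D\to\infty$, we see that for almost every $t$ one value of $D$
works for all $i$.

At such a point $\varphi$ is differentiable, so
$\varphi'(t_i)=\mu(\partial_iA_t)$. For $|u|\le1/(Di^2)$ we get
$$
\nu(A_t)+u\,\nu(\partial_iA_t)-Cu^2\le\varphi(t_i+u)
\le m(A_t)+u\,\mu(\partial_iA_t)+Di^2u^2 .
$$
Let $\Delta=m(A_t)-\nu(A_t)$, which is bounded. If $\Delta>0$, take $u$ of
the appropriate sign with $|u|=\min\{\Delta^{1/2},1/(Di^2)\}$. If
$\Delta=0$, let $u\to0$.
\end{proof}

\begin{Lemma}\label{L:trans}
For each $n$ let $\mathcal G_n$ be a set of functions $\Psi$ on a fixed
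box, with $|\partial_i^2\Psi|\le1$ for all $i$. Suppose that for every
$\delta>0$ there are $e^{o(n)}$ members of $\mathcal G_n$ which approximate
each member, together with all its first partial derivatives, within
$e^{-\delta n}$. Then for almost every $t$, every rational $\delta>0$, all
large $n$ and all $\Psi\in\mathcal G_n$,
$$
|\Psi(t)|\le e^{-\delta n}\quad\Longrightarrow\quad
|\partial_i\Psi(t)|\le2\,i^2e^{-\delta n/3}\quad\text{for all }i .
$$
\end{Lemma}

\begin{proof}
Let $|g''|\le1$ on an interval of length at most $2$, and cut the interval
into pieces of length at most $b/2$. On a piece which meets $\{|g'|\ge b\}$
we have $|g'|\ge b/2$. So $\{|g|\le a,\ |g'|\ge b\}$ has measure at most
$C(a/b+a/b^2)$. For $a=2e^{-\delta n}$ and $b=i^2e^{-\delta n/3}$ this is
at most $Ci^{-2}e^{-\delta n/3}$. Sum over $i$ and over the approximating
functions, and apply the Borel--Cantelli lemma.
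\end{proof}

\section{Rigid subshifts.}\label{RIGID}

Let $K$ be a minimal one-sided subshift and $\mu$ an ergodic measure on
it. A \emph{$K$-word} is a word which occurs in $K$, and $p(n)$ is the
number of $K$-words of length $n$. If $K$ is infinite then $p(n)>n$.
Let $G(n)$ be the strongly connected graph whose vertices and edges are
the $K$-words of lengths $n-1$ and $n$. Its infinite paths form a
transitive subshift of finite type $X_n\supset K$. For an invariant
probability on $X_n$, the distribution of the words of length $n$ is a
convex combination of those given by the simple cycles of $G(n)$.

We use three known facts.

\begin{itemize}
\item[{[F1]}] (\cite{CLT,Bo}) If $A$ is $\alpha$-H\"older on a transitive
subshift of finite type, there is an $\alpha$-H\"older $v$ with
$A\le m(A)+v\circ\s-v$. Equality holds on the support of each maximizing
measure. So if $K$ lies in such a support, all the invariant measures on
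$K$ are maximizing, and $m(A)-\nu(A)\le Ce^{-\alpha n}$ for large $n$ and
all invariant probabilities $\nu$ on $X_n$.
\item[{[F2]}] (\cite{BQ}) For every $q$ there are arbitrarily large $n$
such that $X_{\lceil q\log n\rceil}$ has a periodic orbit of period at most
$n$.
\item[{[F3]}] Let $\mu$ be ergodic for a Lipschitz map of a compact metric
space. Suppose that there is $c>0$ such that, for every $q$ and for
arbitrarily large $n$, some $n$ balls of radius $n^{-q}$ cover a set of
measure $c$. Then $\mu$ has zero entropy. This follows from Katok's
entropy formula \cite{Ka}, since each ball lies in a dynamical ball of
length proportional to $q\log n$.
\end{itemize}

\medskip
\noindent{\bf Definition:} Let $\lambda>1$. We say that $K$ is
\emph{$\lambda$-rigid} if, for all large $m$, every invariant probability
$\nu$ on $X_{\lceil\lambda m\rceil}$ satisfies $\nu[w]=\mu[w]$ for all words
$w$ of length $m$. It is \emph{rigid} if this holds for some $\lambda$.
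\medskip

To check rigidity it is enough to show that all the simple cycles of
$G(\lceil\lambda m\rceil)$ give the same frequency to each such $w$.

\begin{Lemma}\label{L:crit}
Suppose that $K$ has zero topological entropy, and that
$$
|\nu[w]-\mu[w]|\le Ce^{Cm-cn}+Ce^{-cm}
$$
for all large $m\le n$, all words $w$ of length $m$ and all invariant
probabilities $\nu$ on $X_n$. Then $K$ is rigid.
\end{Lemma}

\begin{proof}
Take $n=\lambda m$ with $\lambda$ a large integer. The frequencies of $w$ in
two simple cycles of $G(n)$ differ by at most $Ce^{-cm}$. They are
fractions with denominators at most $p(n)=e^{o(m)}$, so they are equal.
\end{proof}

The subshift $K$ is \emph{linearly recurrent}, with integer constant $L$,
if each $K$-word of length $n$ occurs in each $K$-word of length $Ln$. The
first two items below are standard \cite{DHS}.

\begin{Lemma}\label{L:LR}
Let $K$ be infinite and linearly recurrent with constant $L$.
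\begin{itemize}
\item[{\rm[1]}] We have $p(n)\le Ln$. A $K$-word of length $n$ has measure
at least $1/(Ln)$, and two of its occurrences in a $K$-word are more than
$n/(2L)$ apart.
\item[{\rm[2]}] A $K$-word of length $n$ has at most $C(L)$ extensions to
a $K$-word on a given interval of length at most $4n$.
\item[{\rm[3]}] Let $\cS_L$ be the set of two-sided sequences, on the
alphabet of $K$, with at most $Lm$ subwords of each length $m$. Then every
$K$-word occurs in $\cS_L$, and $\cS_L$ has $e^{o(n)}$ words of length $n$.
\end{itemize}
\end{Lemma}

\begin{proof}
The first two claims of [1] are immediate. Occurrences at distance $k$
give a $k$-periodic word of length $n+k$. It has at most $k<p(k)$ subwords
of length $k$, so $n<Lk$. For [2], all the extensions occur in one word of
length $4Ln$, and [1] applies. For [3], choose the set of subwords of
length $m$ and then the successive blocks of length $m$. This gives at
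most $C_m(Lm)^{n/m}$ words of length $n$, and $m$ is arbitrary.
\end{proof}

\begin{Proposition}\label{P:rigid}
If $K$ is infinite and $\lambda$-rigid, then it is linearly recurrent and
$\lambda^3\ge12$.
\end{Proposition}

\begin{proof}
Take $n_0$ large, $n_{k+1}=\lceil\lambda n_k\rceil$ and $G_k=G(n_k)$. Let
$P_k$ be the greatest common divisor of the lengths of the closed paths of
$G_k$. Then $Q_k=P_{k+1}/P_k$ is an integer. Each vertex and edge of $G_k$
has a \emph{phase} modulo $P_k$, which advances by one along a path. The
edges of each phase have total measure $1/P_k$.

\smallskip
\noindent{\bf Step one:} A closed path of length $l$ in $G_{k+1}$ passes
$l\mu[w]$ times over each edge $w$ of $G_k$. So $P_{k+1}\mu[w]$ is a
positive integer, and
\begin{equation}\label{E:freq}
1/P_{k+1}\le\mu[w]\le1/P_k .
\end{equation}
Hence $G_k$ has at most $Q_k$ edges of each phase. Since $K$ is infinite,
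$Q_k\ge2$. We claim that
\begin{equation}\label{E:paths}
\text{a path in $G_{k+1}$ of a given length $l\le P_k$ is determined by
its endpoints.}
\end{equation}
Indeed, close two such paths by the same return path. The two closed paths
pass equally often over each edge of $G_k$, and so do the original ones.
Their edges in $G_k$ have distinct consecutive phases, starting from the
same phase. So these edges come in the same order, and the paths agree.

\smallskip
\noindent{\bf Step two:} We prove linear recurrence. Here we may increase
$\lambda$ to an integer. Let $H(n)$ be the entropy of $\mu$ on words of
length $n$, and let $D_k=H(n_{k+1})-H(n_k)$. Since $H$ is concave,
$D_{k+1}\le\lambda D_k$. By \eqref{E:freq},
$\log P_k\le H(n_k)\le\log P_{k+1}$. Therefore
$$
\log2\le\log Q_{k+1}\le D_k+D_{k+1}\le(1+\lambda)D_k ,
$$
and in particular all the $D_k$ are bounded below.

The stationary Markov chain on $G_{k+1}$ with edge distribution $\mu$ has
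entropy $H(n_{k+1})-H(n_{k+1}-1)\ge D_{k+1}/n_{k+2}$ per step. By
\eqref{E:paths}, at most $Q_{k+1}$ paths of length $P_k$ leave a given
vertex. So $P_kD_{k+1}/n_{k+2}\le\log Q_{k+1}$, and
$$
\frac{P_k}{n_k}\le CD_k\le CD_{k-2}\le C\log\frac{P_k}{P_{k-2}}
\le C\log\frac{\lambda^3P_k}{n_k}.
$$
The last inequality uses $P_{k-2}\ge p(n_{k-3})\ge n_{k-3}$. It follows that
$P_k\le Cn_k$. The graph $G_{k+1}$ has at most $P_{k+2}$ vertices, and each
of its closed paths covers $G_k$. Hence every $K$-word of length
$n_{k+1}+P_{k+2}\le Cn_k$ contains all the $K$-words of length $n_k$.

\smallskip
\noindent{\bf Step three:} We return to the given $\lambda$, and show that
$Q_k=Q_{k+1}=Q_{k+2}=2$ is impossible. Each graph has a \emph{branch
vertex}, that is, one with at least two outgoing edges. In a graph with at
most two edges per phase, a branch vertex is the only vertex of its phase.

If $G_{k+1}$ had two branch vertices, one would follow the other at
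distance at most $P_{k+1}/2=P_k$, contrary to \eqref{E:paths}. So $G_{k+1}$
is the union of two loops $a$, $b$ of length $P_{k+1}$ based at its branch
vertex. In $G_{k+2}$, take two loops of length $P_{k+2}=2P_{k+1}$ which
leave a branch vertex by different edges. They are different simple
cycles, so they give different periodic orbits. But each covers $G_{k+1}$,
so both give the orbit of $(ab)^\infty$. This is a contradiction.

Thus $P_{k+3}\ge12P_k$. Since $P_k\le p(n_k)\le C\lambda^k$, we get
$\lambda^3\ge12$.
\end{proof}

\section{Smoother perturbations of a H\"older function.}\label{SMOOTHER}

\begin{proof}[Proof of theorem A]
[1] Choose $\beta'$ and $\lambda$ with $\beta<\beta'<\lambda\alpha$ and
$\lambda^3<12$. Number the words of $\Sigma^+$ in order of length, and put
$$
A_t=A+\e\sum_w t_w\,e^{-\beta'|w|}\,1_{[w]},\qquad t\in\cT .
$$
The perturbations form a compact subset of $C^\beta$, of size $O(\e)$. We
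show that $A_t$ is almost surely locked. As $A$ and $\e$ are arbitrary,
this gives prevalence and density. Openness is clear.

Let $K$ be a minimal set in the support of a maximizing measure of $A_t$,
and let $\mu$ be ergodic on $K$. By [F1] and lemma~\ref{L:quad}, almost
surely
$$
|\mu[w]-\nu[w]|\le Ce^{C|w|}\big(m(A_t)-\nu(A_t)\big)^{1/2}.
$$
Given $q$, use [F1] and [F2] with a much larger exponent. We obtain a
periodic orbit whose at most $n$ cylinders of length $\lceil q\log n\rceil$
have total $\mu$-measure at least $1/2$. By [F3] and the variational
principle, $K$ has zero topological entropy. Suppose that $K$ is infinite.
By [F1], lemma~\ref{L:crit} and proposition~\ref{P:rigid}, it is linearly
recurrent.

Fix $L$ and let $n=\lceil\lambda m\rceil$. There are $e^{o(n)}$ periodic
measures of period at most $Ln$ whose words of length $n$ occur in
$\cS_L$. If two of them, $\nu$ and $\nu'$, differ on a word $w$ of length
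$m$, then they differ on it by at least $(Ln)^{-2}$. Varying $t_w$, we see
that the event $|(\nu-\nu')(A_t)|\le ne^{-\alpha n}$ has probability at most
$Cn^3e^{\beta'm-\alpha n}$. This is exponentially small. So almost surely,
for every $L$, none of these events occurs for large $m$.

By [F1], any two simple cycles of $G(n)$ satisfy
$|(\nu-\nu')(A_t)|\le Ce^{-\alpha n}$. Hence they agree on the words of
length $m$, and $K$ is $\lambda$-rigid. This contradicts
proposition~\ref{P:rigid}. So $A_t$ has a periodic maximizing measure.

Let $O$ be a periodic orbit and $\nu_O$ its measure. Let $\psi$ be the
indicator of the complement of a small clopen neighbourhood of $O$. Then
$\dist(x,O)^\alpha\le C\sum_{k\ge0}e^{-\alpha k}\psi(\s^kx)$. Any
$h\in C^\alpha$ vanishes on $O$ after subtracting a constant and a
coboundary of norm at most $C\|h\|_\alpha$. Therefore
$|(\nu-\nu_O)(h)|\le C\|h\|_\alpha\,\nu(\psi)$ for all invariant $\nu$. So
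if $\nu_O$ maximizes $B$, then $B-u\psi$ is locked at $O$ for every $u>0$.
On a line parallel to $\psi$ there is thus at most one unlocked function
maximized by $\nu_O$. Since $\psi$ is a finite sum of cylinder indicators
and there are countably many $O$, Fubini's theorem finishes the proof.

\smallskip
[2] Let $K$ be the minimal subshift of the primitive substitution
$$
\zeta(0)=1100010,\qquad\zeta(1)=1101000 .
$$
The word $11$ appears only at the start of a block. By induction, the
position of $x\in K$ inside its $\zeta^k$-block is determined by $C7^k$
coordinates of $x$. In particular $K$ is infinite.

Let $g$ depend on $m$ coordinates, and take the least $k$ with
$m\le7^{k-1}$. Every $\zeta^k$-block begins with $\zeta^{k-1}(1)$. So the sum
of $g$ along a block $\zeta^k(a)$ depends only on $a$. The words $\zeta(0)$
and $\zeta(1)$ have the same number of ones, so the average $\bar g$ of $g$
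along a $\zeta^{k+1}$-block is constant. Let $-v(x)$ be the sum of
$g-\bar g$ from $x$ to the end of its $\zeta^{k+1}$-block. Then
$g=\bar g+v\circ\s-v$ on $K$. The function $v$ depends on $C_*m$
coordinates and $|v|\le Cm\|g\|_0$. We extend it by zero on the other
cylinders of that length.

Any $g\in C^\beta$ is a sum of such functions $g_m$ with
$\|g_m\|_0\le C\|g\|_\beta e^{-\beta m}$. If $\beta>C_*\alpha$, we can sum the
corresponding $v_m$ in $C^\alpha$. We get a constant $\bar g$ and a function
$v$ with
$$
|g-\bar g-v\circ\s+v|\le C\|g\|_\beta\,\dist(\cdot,K)^\alpha .
$$
Take $A=-\dist(\cdot,K)^\alpha$. For small $g$, all the maximizing measures
of $A+g$ lie on $K$, which has no periodic orbit.
\end{proof}

\section{Two lemmas on linearly recurrent subshifts.}\label{LR}

The first lemma finds cycles of words. Different words of a cycle separate
close to a common core, while consecutive ones agree for much longer on
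one side.

\begin{Lemma}\label{L:cycle}
Let $K$ be infinite and rigid, and let $D\ge2$ be an integer. There are
$c>0$ and $H\ge2$ with the following property. For arbitrarily large $n$
there are an integer $R$ with $cn\le R\le n/D$, a word $w$ of length $n$,
and words $a_i$, $b_i$ $(i\in\mathbb Z/H)$ of length $DR$, such that:
\begin{itemize}
\item[{\rm[1]}] $a_iwb_i$ and $a_{i+1}wb_i$ are $K$-words for all $i$;
\item[{\rm[2]}] the $a_i$ have pairwise different suffixes of length $R$,
and the $b_i$ have pairwise different prefixes of length $R$.
\end{itemize}
\end{Lemma}

\begin{proof}
A $K$-word is left (right) \emph{special} if it has at least two
extensions by one letter on the left (right). It is \emph{bispecial} if it
is both. Given $k$, there is $l\in[k,2k)$ with $p(l+1)-p(l)\le2L$. So there
are boundedly many special words of length $l$. A bispecial word with
length in $[2k,4k]$ begins and ends with such words. By lemma~\ref{L:LR}
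the number of these bispecial words is bounded. Hence there are
$c_1\in(0,1)$ and arbitrarily large $N$ such that no bispecial word has
length in $[(1-c_1)N,N]$.

Let $\nu$ be the measure of a simple cycle of $G(N)$ and let
$\eta=\nu-\mu$. The cycle misses some edge, so $\eta$ is nonzero on some
word of length $N$. Any word of length at most $N$ on which $\eta$ is
nonzero is a $K$-word. Let $v$ be a shortest one, and let $\ell$ be its
length. By rigidity, $\ell\to\infty$ with $N$. As $\eta$ vanishes on shorter
words, removing the two end letters of $v$ leaves a bispecial word. So
$\ell-2<(1-c_1)N$.

Place $v$ on $[0,\ell)$. For $1\le\rho\le\ell/4$ let $v_\rho$ be its
restriction to $[\rho,\ell-\rho)$. Let $e^-(\rho)$ and $e^+(\rho)$ count the
$K$-words on $(-\rho,\ell-\rho)$ and on $[\rho,\ell+\rho-1)$ which extend
$v_\rho$. Both numbers are at most an integer $C_0=C_0(L)$.

Let $\rho<\rho'$, and consider the extensions of $v_\rho$ to
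$(-\rho',\ell-\rho)$. By restriction they map onto the set counted by
$e^-(\rho)$, and injectively into the set counted by $e^-(\rho')$. So $e^-$
is nondecreasing. If $e^-(\rho)=e^-(\rho')$, each word counted by
$e^-(\rho)$ has exactly one extension to $(-\rho',\ell-\rho)$. The same holds
on the right.

Let $\rho_0=\lfloor c_1(2D)^{-2C_0}\ell/10\rfloor$. Among the numbers
$\rho=(2D)^k\rho_0$, $0\le k<2C_0$, there is one with
$e^\pm(\rho)=e^\pm(2D\rho)$ for both signs. Put $w=v_\rho$, $n=\ell-2\rho$
and $R=2\rho-1$. Then $cn\le R\le n/D$ and $n+2R\le N$.

Consider the matrix $\eta[awb]$, where $a$ and $b$ have length $R$. It is
nonzero, because $\eta[v]$ is a sum of some of its entries. Its row and
column sums vanish, because $n+R=\ell-1$. So each nonzero row or column has
at least two nonzero entries. Its support, seen as a bipartite graph,
therefore contains a simple cycle of length $2H$, with $2\le H\le C_0$.
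This gives words $a_i$, $b_i$ of length $R$ satisfying [1] and [2].

Extend each $a_iwb_i$ and $a_{i+1}wb_i$ to a $K$-word with $DR$ letters on
both sides of $w$. By the choice of $\rho$, the left extension depends only
on the word $a$ and the right extension only on the word $b$. Finally,
pass to a subsequence on which $H$ is constant.
\end{proof}

Let $s_1\ge s_2\ge\cdots$ denote singular values. An invertible linear
cocycle $L^n(x)$ over a compact invariant set is \emph{dominated at $l$}
if $(s_{l+1}/s_l)(L^n(x))\le Ce^{-cn}$. By the theorem of Bochi and
Gourmelon \cite{BGo}, this is equivalent to a dominated splitting over the
natural extension, with fast bundle of dimension $l$. The slow bundle
depends only on the forward orbit, so it is defined on the set itself.

\begin{Lemma}\label{L:uniform}
Let $L^n$ be an invertible H\"older cocycle over an infinite linearly
recurrent $K$, and let $-\log\kappa_0$ be its least Lyapunov exponent.
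There is a nonzero continuous invariant subbundle $E$ such that
$|L^ne|=\kappa_0^{-n}e^{o(n)}$ uniformly for unit vectors $e\in E$. On the
quotient by $E$, which may be zero, $\|(L^n)^{-1}\|\le C\kappa_0^ne^{-cn}$.
\end{Lemma}

\begin{proof}
Let $\lambda$ be the top exponent. Suppose that
$|\frac1n\log\|L^n(x)\|-\lambda|>\e$ for some $x$ and a large $n$. By
H\"older continuity there is a constant $J$ such that $\log\|L^n\|$ varies
by at most $1$ on the cylinder $Z$ of length $Jn$ around $x$. Let
$\delta>0$ be small. By lemma~\ref{L:LR}, the sets $\s^{-k}Z$,
$0\le k\le\delta n$, are disjoint and have total measure at least
$\delta/(LJ)$. On them, $|\frac1n\log\|L^n\|-\lambda|>\e/2$. For large $n$
this contradicts Kingman's theorem.

So the convergence is uniform. Applying this to the exterior powers, each
$\frac1n\log s_l(L^n)$ converges uniformly. Let $E$ be the slow bundle at
the last gap between exponents, or the whole bundle if there is no gap.
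\end{proof}

\section{Dominated maximizing sets.}\label{DOMINATED}

We now work with the maps \eqref{E:ft}. Each is conjugate to $f_0$ by a
bi-H\"older homeomorphism close to the identity \cite{Sh}. We use the
conjugacies to identify points, sets and measures for different $t$.

Fix a set $I\subset\{1,\dots,d-1\}$ with at most two elements. Fix real
weights $\gamma_l$, $l\in I\cup\{d\}$, with $\gamma_l\ne0$ for $l\in I$ and
$$
\gamma:=\sum_l l\,\gamma_l\ne0 .
$$

\begin{Proposition}\label{P:dom}
For almost every $t$ the following holds. Let $K$ be a minimal set of
$f=f_t$ on which $Df$ is dominated at each $l\in I$. Suppose that all the
invariant probabilities on $K$ maximize $\sum\gamma_l\chi_l$. Then $K$ is a
periodic orbit.
\end{Proposition}

We shall apply lemmas \ref{L:quad} and \ref{L:trans} to data taken from
countable lists which do not depend on $t$. We discard the union of the
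exceptional sets, and fix $t$ and an infinite $K$ as in the statement. We
first set up some notation and then reach a contradiction in four steps.

\medskip
\noindent{\bf The potential.}
Let $\hat M$ be the bundle of flags $(W_l)_{l\in I}$ in $TM$, where $W_l$
has codimension $l$. Put $W_d=0$. We embed $\hat M$ in a Euclidean space in
order to write vectors, covectors and derivatives in coordinates. A local
diffeomorphism $f$ induces a map $\hf$ of $\hat M$ and a function
$$
a_f(x,W)=\sum_l\gamma_l\log\big|\det\big(Df:T_xM/W_l\to
T_{fx}M/Df\,W_l\big)\big| .
$$
We write $a=a_f$. The slow bundles lift $x\in K$ to a point $\hx\in\hat M$.
By domination, $\hf$ expands the fibre directions at these points. So the
lifted set $\hat K$ is a repeller, that is,
$$
\kappa_0:=\lim_n\ \max_{\hat K}\|(D\hf^n)^{-1}\|^{1/n}<1 .
$$

Let $U\supset K$ be a finite union of balls from a countable base, and let
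$\Lambda$ be the set of points whose $f_0$-orbit stays in $\overline U$. Let
$\kappa\in(\kappa_0,1)$ be rational. If $U$ and a box around $t$ are small
enough, the domination and the lift $\hx$ persist on $\Lambda$ for all
parameters in the box. The branches $\tau$ of $\hf^{-n}$ along lifted orbits
are then defined on balls of a fixed radius, and they contract at a rate
less than $\kappa$. Differentiating by the chain rule costs only powers of
$n$. Thus, uniformly in $i$, the derivatives $\partial_i\tau$,
$\partial_i^2\tau$ are bounded, and
\begin{equation}\label{E:branch}
\text{$D\tau$ and its derivatives of order $\le3$ in the point and in
$t_i$ are $o(\kappa^n)$.}
\end{equation}
The point $\hx$ is a limit of images under such branches. So the H\"older
functions $A_t(x)=a_{f_t}(\hx)$ on $\Lambda$ satisfy the hypotheses of
lemma~\ref{L:quad}. Also, if two orbits stay close for $n$ steps, their
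initial lifts differ by $o(\kappa^n)$, together with the derivatives
$\partial_i$ and $\partial_i^2$. For invariant $\nu$ on $\Lambda$ we have
$\nu(A_t)=\sum\gamma_l\chi_l(\nu)$. We write $A=A_t$.

\medskip
\noindent{\bf Variations.}
For a smooth vector field $Y$, let $\partial_Y$ be the derivative obtained
by adding a multiple of $Y$ to the field inside the exponential in
\eqref{E:ft}. Expanding $Y$ in the basis $Y_i$, we find $s$ such that
\begin{equation}\label{E:sob}
|\partial_Y\Psi|\le C\|Y\|_{C^s}\ \sup_i\,i^{-2}|\partial_i\Psi|
\end{equation}
for all the quantities $\Psi$ below. To first order this variation is
$f\circ\phi_u$, where $\phi_u$ is the flow of $V=\Theta Y$ and $\Theta$ is a
fixed $C^{r-1}$ automorphism of $TM$.

Let $\hV$ be the field induced by $V$ on $\hat M$, and let
$\dot a_V=\frac d{du}\big|_{u=0}a_{\phi_u}$. Both are linear in the $1$-jet
of $V$. Where $V=0$ and $DV=\mathrm{Id}$, we have $\hV=0$ and
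$\dot a_V=\gamma$. Differentiate the orbit equation and the identity
$a_{f\circ\phi}=a_f\circ\hat\phi+a_\phi$. This gives
$\partial_Y\hx=-\sum_{k\ge0}(D\hf^k(\hx))^{-1}\hV(\hf^k\hx)$ and
\begin{equation}\label{E:var}
\partial_YA(x)=\dot a_V(\hx)
-\sum_{k\ge1}Da(\hx)\,(D\hf^k(\hx))^{-1}\,\hV(\hf^k\hx).
\end{equation}
Let $\mu$ be ergodic on $K$. By lemma~\ref{L:quad} and \eqref{E:sob},
every invariant probability $\nu$ on $\Lambda$ satisfies
\begin{equation}\label{E:quad}
|(\mu-\nu)(\partial_YA)|\le C\|Y\|_{C^s}\big(m(A)-\nu(A)\big)^{1/2}.
\end{equation}

\medskip
\noindent{\bf Step one:} \emph{$K$ has zero entropy.}

Lift $K$ to a minimal subshift by a Markov partition, and apply [F1] and
[F2] there. For every $q'$ and arbitrarily large $n$, we get a periodic
orbit $O\subset\Lambda$ with at most $n$ points and
$m(A)-\nu_O(A)\le n^{-q'}$.

Let $q\ge2$ and $\rho=n^{-q}$. In a chart, take the field
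$(v_1(x_1),\dots,v_d(x_d))$ defined as follows. The derivative
$v_l'\in[0,1]$ equals $1$ at the $l$-th coordinates of the points of $O$,
and is supported within $\rho^2$ of them. We can take $|v_l|\le2n\rho^2$.
Glue these fields with a fixed partition of unity. Then multiply by a
cutoff which equals $1$ on $B(O,\rho/2)$ and is supported in $B(O,\rho)$.
The resulting field $V_0$ satisfies
$$
\|V_0\|_{C^0}\le Cn\rho^2,\qquad\|V_0\|_{C^1}\le C,\qquad
\|V_0\|_{C^s}\le C\rho^{-2s},
$$
and $DV_0=\mathrm{Id}+O(n\rho^2)$ on $O$.

Let $Y=\Theta'V_0$, where $\Theta'$ is a fixed smooth automorphism close
enough to $\Theta^{-1}$. By \eqref{E:var},
$|\nu_O(\partial_YA)|\ge|\gamma|/2$ and
$|\mu(\partial_YA)|\le C\mu(B(O,\rho))$. If $q'$ is large, \eqref{E:quad}
gives $\mu(B(O,\rho))\ge c$. By [F3], $\mu$ has zero entropy. This holds for
each ergodic $\mu$, so $K$ has zero topological entropy.

\medskip
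\noindent{\bf Step two:} \emph{$K$ is a rigid subshift.}

By step one, $K$ is covered by $e^{o(n)}$ sets of diameter $Ce^{-cn}$. So it
is totally disconnected. Cover it by finitely many small open sets with
disjoint closures, each a finite union of basic balls. Itineraries
identify $K$ with a subshift. By shadowing, for large $N$ they identify
$X=X_N$ with a subset of $\Lambda$. Only countably many such embedded
subshifts $X$ can arise.

Cylinders of $X$ of length $m$ have diameter at most $Ce^{-cm}$, and
different ones are at least $ce^{-Cm}$ apart. Let $Z$ be such a cylinder,
with $m$ large, and prescribe a $2$-jet of bounded size at a point of $Z$.
Multiplying a polynomial field in a chart by a cutoff, we obtain a smooth
$Y$ with $\|Y\|_{C^s}\le Ce^{Cm}$ such that $V=\Theta Y$
\begin{itemize}
\item has the prescribed $2$-jet;
\item agrees near $Z$ with a field of $C^3$ norm at most $C$;
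\item vanishes near $X\setminus Z$.
\end{itemize}
We call it a \emph{test field} for $Z$.

Prescribe $V=0$ and $DV=\mathrm{Id}$. Then \eqref{E:var} gives
$\partial_YA=\gamma1_Z+O(e^{-cm})$ on $X$. By \eqref{E:quad}, [F1] and
lemma~\ref{L:crit}, $K$ is rigid. So it is linearly recurrent, with some
constant $L$. Let $E$ be the bundle given by lemma~\ref{L:uniform} for the
cocycle $D\hf$ on $\hat K$. The number $\kappa_0$ in that lemma is the one
defined above.

\medskip
\noindent{\bf Step three:} \emph{Different pasts are transversal along
$E$.}

Let $\bar X$ and $\bar K$ be the two-sided versions of $X$ and $K$. For
$x\in\bar X$ let $\hx_k$ be the lift of the point $x_kx_{k+1}\cdots$. If
$x$ and $y$ agree on $[0,N)$, let $z=[x,y]$ have the negative coordinates
of $x$ and the others of $y$. Define
$$
u_x(y)=\sum_{k<0}\big(a(\hat z_k)-a(\hx_k)\big),\qquad
\ell(x)=\sum_{k<0}Da(\hx_k)\,\big(D\hf^{|k|}(\hx_k)\big)^{-1}.
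$$
Here $\ell(x)$ is a covector at $\hx_0$. A \emph{merging pair} is a pair
$x$, $x'$ with $x_{-1}\ne x'_{-1}$ and $x_k=x'_k$ for $k\ge0$. For such a
pair and $n\ge0$, put
$$
\omega=\ell(x)-\ell(x'),\qquad
\omega_n=\ell(\s^nx)-\ell(\s^nx')=\omega\circ(D\hf^n(\hx_0))^{-1}.
$$
For sequences $z^i$, $i\in\mathbb Z/H$, which agree on $[0,n)$, put
$$
\Phi=\sum_i u_{z^{i+1}}(z^i).
$$

Fix $H$ and a rational $\kappa\in(\kappa_0,1)$. Shrink $X$ and the box so
that \eqref{E:branch} holds. Let $\mathcal G_n$ consist of the functions
$\kappa^{-n}\Phi$ and the coordinates of $\kappa^{-n}\omega_n$, formed from
sequences in $\bar X\cap\cS_L$. By \eqref{E:branch}, their derivatives
$\partial_i^2$ are bounded by $1$ for large $n$. Given $\delta$, there is $J$
such that changing the sequences outside $[-Jn,Jn]$ changes these
functions and their first derivatives by at most $e^{-\delta n}$. By
lemma~\ref{L:LR}[3], lemma~\ref{L:trans} applies. With \eqref{E:sob} we
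obtain, for rational $\delta>0$, large $n$, and $\Psi=\Phi$ or
$\Psi=\omega_n$ formed from sequences in $\bar K$,
\begin{equation}\label{E:small}
|\Psi|\le\kappa^ne^{-\delta n}\quad\Longrightarrow\quad
|\partial_Y\Psi|\le C\|Y\|_{C^s}\,\kappa^ne^{-\delta n/3}
\quad\text{for all }Y.
\end{equation}

\smallskip
\noindent{\bf Claim:} For every merging pair in $\bar K$, we have
$\omega|_E\ne0$.
\smallskip

Suppose that $\omega|_E=0$. Then $|\omega_n|\le\kappa_0^ne^{-\delta n}$ for some
rational $\delta>0$ and all large $n$. Let $e\in E$ be a vector at $\hx_0$,
and put $e_n=D\hf^ne$ and $L_n=D\hf(\hx_n)$. Using \eqref{E:small} with
$\kappa<\kappa_0e^{\delta/3}$, we get $(\partial_Y\omega_n)(e_n)\to0$ for each
$Y$. Differentiate $\omega_{n+1}L_n=\omega_n$, apply it to $e_n$ and sum. This
gives
\begin{equation}\label{E:ident}
(\partial_Y\omega)(e)=\sum_{n\ge0}\omega_{n+1}\,(\partial_YL_n)\,e_n ,
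\end{equation}
where $|\omega_{n+1}|\,|e_n|$ decays exponentially.

Let $p\in K$ be the point $x_{-1}x_0\cdots$. Since $K$ has no eventually
periodic point, $p$ appears only once in the two orbits of $x$ and $x'$.
Take test fields for cylinders shrinking to $p$, with a fixed $2$-jet at
$p$ such that $\hV(\hat p)=0$. Along the two orbits their $2$-jets are
bounded, and are eventually zero at each point other than $p$. So the
velocities $\partial_Y\hx_k$ and $\partial_Y\hx'_k$ are bounded, and each
tends to zero. By dominated convergence the right side of \eqref{E:ident}
tends to zero, and on the left side only the variation of the step at $p$
survives. We have
$\ell(x)=\big(Da(\hat p)+\ell(\s^{-1}x)\big)L_{-1}^{-1}$, so in the limit
\begin{equation}\label{E:jet}
D\dot a_V(e')-\ell(\s^{-1}x)\,D\hV(e')=0
\qquad\text{for all }e'\in E_{\hat p}.
\end{equation}
We contradict this by finding $e'$ and a jet with $\hV(\hat p)=0$,
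$D\hV(e')=0$ and $D\dot a_V(e')\ne0$.

Suppose first that some $e'\in E_{\hat p}$ projects to $v\ne0$ in $T_pM$.
Choose a linear form $\xi$ with $\xi(v)=1$. Let $V$ have zero $1$-jet at
$p$, and
$$
D^2V(w,w')=\xi(w)w'+\xi(w')w-\xi(w)\xi(w')v .
$$
Then $D^2V(v,\cdot)=\mathrm{Id}$. Along a curve with parameter $h$ tangent
to $e'$, we have $V=O(h^2)$ and $DV=h\,\mathrm{Id}+O(h^2)$. So $D\hV(e')=0$
and $D\dot a_V(e')=\gamma\ne0$.

Suppose now that $E_{\hat p}$ is tangent to the fibre. Then it contains a
vector $e'\ne0$ which moves only one subspace of the flag. This is clear
if $I$ has one element. If $I=\{l<l'\}$, the vectors which move only $W_l$
and those which move only $W_{l'}$ form two invariant bundles. The quotient
of the vertical bundle by their direct sum is
$\operatorname{Hom}(W_{l'},TM/W_l)$. Its least exponent is
$\lambda_l-\lambda_{l'+1}>\lambda_l-\lambda_{l+1}\ge-\log\kappa_0$. So
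$E_{\hat p}$ lies in the direct sum. Being the space of vectors of slowest
growth, it contains both components of each of its vectors.

Write $e'$ as a nonzero map $S:W_l\to W_l^\perp$, where $W_l$ is the
subspace that it moves. Let $V(p)=0$, and let $DV(p)$ be $0$ on $W_l$ and
$S^*$ on $W_l^\perp$. This linear map preserves the flag. When $W_l$ is
replaced by the graph of $hS$, we have $\hV=O(h^2)$, and $\dot a_V$ changes
by $-\gamma_lh\operatorname{tr}(S^*S)+O(h^2)$. Again \eqref{E:jet} fails.
The claim is proved.

By compactness, $\|\omega|_E\|\ge c$ for all merging pairs which are close
enough to $\bar K\times\bar K$ and whose common future is in $K$.

\medskip
\noindent{\bf Step four:} \emph{The contradiction.}

Let $C_1$ be such that the test fields for cylinders of length $(4L+1)R$
have $\|Y\|_{C^s}\le Ce^{C_1R}$. It is fixed in step two and does not depend
on $\kappa$. Choose $D\ge4L+2$ with $e^{C_1}\kappa_0^{D/8}\le1$. Apply
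lemma~\ref{L:cycle}, along a subsequence on which $R/n\to c_0>0$. Then
choose a rational $\kappa$ with
\begin{equation}\label{E:kappa}
\kappa_0<\kappa<\min\{\kappa_0^{1/2},\ \kappa_0^{1-c_0}\}.
\end{equation}
Take $z^i,y^i\in\bar K$ containing $a_iwb_i$ and $a_{i+1}wb_i$
respectively, with $w$ on $[0,n)$. Form $\Phi$ from the $z^i$.

\smallskip
\emph{Upper bound.} Let $v$ be given by [F1] for $A$ on $X$. For
$x,y\in\bar K$ agreeing on $[0,n)$, put
$\Delta(x,y)=v(y)-v(x)-u_x(y)$. Sum the inequality of [F1] along the past
of $[x,y]$, and the equality along the past of $x$. This gives
$\Delta(x,y)\ge0$. If $x$ and $y$ agree on $[-k,l)$, the first $k$ terms of
$u_x(y)+u_y(x)$ cancel. Hence
$$
0\le\Delta(x,y)\le\Delta(x,y)+\Delta(y,x)\le C\kappa^{k+l},\qquad
|v(x)-v(y)|\le C\kappa^l .
$$
Since $z^{i+1}$ and $y^i$ agree on $[-DR,n)$, we have
$\Delta(z^{i+1},y^i)\le C\kappa^{n+DR}$. Since $y^i$ and $z^i$ agree on
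$[0,n+DR)$, the same bound holds for $\Delta(z^{i+1},z^i)$. Around the cycle
the values of $v$ cancel, so
$$
|\Phi|=\sum_i\Delta(z^{i+1},z^i)\le C\kappa^{n+DR}.
$$
Apply \eqref{E:small} with $\delta$ slightly less than $c_0D|\log\kappa|$.
For the test fields just mentioned we get
\begin{equation}\label{E:upper}
|\partial_Y\Phi|\le Ce^{C_1R}\kappa^{n+DR/4}\le C\kappa^n .
\end{equation}

\smallskip
\emph{Lower bound.} Let $l_0=n-4LR$, and let $Z$ be the cylinder of the
word which $z^1$ shows on $[l_0,n+R)$. Let $e\in E$ be a unit vector at
$\hat z^1_{l_0}$. Every tangent vector of $\hat M$ is induced by a $1$-jet,
so there is a test field for $Z$ with $\hV(\hat z^1_{l_0})=e$.

Put $\tilde z^i=[z^{i+1},z^i]$. Then
$$
\partial_Y\Phi=\sum_i\sum_{k<0}
\big(\partial_YA(\s^k\tilde z^i)-\partial_YA(\s^kz^{i+1})\big).
$$
By \eqref{E:var}, $\partial_YA(\s^kx)=\dot a_V(\hx_k)-\sum_{l>k}T_{k,l}(x)$,
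where
$$
T_{k,l}(x)=Da(\hx_k)\,\big(D\hf^{l-k}(\hx_k)\big)^{-1}\,\hV(\hx_l),
\qquad|T_{k,l}|\le C\kappa^{l-k}.
$$
We sort the terms according to $l$.

\begin{itemize}
\item[{[a]}] $l<l_0-2R$. The sequences $\tilde z^i$ and $z^{i+1}$ agree on
$(-\infty,n)$. So at time $l$ both or neither lie in $Z$, and their lifts
are $C\kappa^{n-l}$ close. By \eqref{E:branch} their terms $T_{k,l}$ differ
by at most $C\kappa^{n-k}$. The same holds for the terms $\dot a_V$. The
total is $O(n\kappa^n)$.
\item[{[b]}] $0<|l-l_0|\le2R$. From time $0$ on, all the sequences are in
$K$, and they show the same word of length $4LR$ at time $l_0$. By
lemma~\ref{L:LR}[1], none of them lies in $Z$ at time $l$. These terms
vanish.
\item[{[c]}] $l>l_0+2R$. The total is $O(\kappa^{l_0+2R})$.
\item[{[d]}] $l=l_0$. The $b_i$ have different prefixes, so only
$\tilde z^1$ and $z^1$ lie in $Z$. Up to sign the total is
$\big(\ell(\tilde z^1)-\ell(z^1)\big)\big((D\hf^{l_0})^{-1}e\big)$.
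\end{itemize}

The last difference between $\tilde z^1$ and $z^1$ is in $[-R,0)$. After a
shift they form a merging pair. For large $n$ this pair is close to
$\bar K\times\bar K$, because $\tilde z^1$ agrees with $y^1$ on
$[-DR,n+DR)$. By step three and lemma~\ref{L:uniform}, we can choose $e$ so
that the total in [d] has modulus at least $\kappa_0^{l_0+R}e^{-o(n)}$.
Comparing with \eqref{E:upper}, and using $l_0+2R\le n$,
$$
\kappa_0^{l_0+R}e^{-o(n)}\le Cn\,\kappa^{l_0+2R}
\le Cn\,(\kappa/\kappa_0)^n\,\kappa_0^{l_0+2R}.
$$
Taking $n$-th roots gives $\kappa\ge\kappa_0^{1-c_0}$, contrary to
\eqref{E:kappa}. This proves proposition~\ref{P:dom}. \qed

\section{Extremal norms.}\label{NORMS}

Write $\chi=\chi_j-\iota\chi_d$ with $\iota\in\{0,1\}$, and let
$\gamma=j-\iota d\ne0$. For a $C^2$ expanding map $f$, consider the bundle
$\cE=\bigwedge^jT^*M$ and the maps
$$
G_x=|\det Df_x|^{-\iota}\big({\textstyle\bigwedge^j}Df_x\big)^*
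:\cE_{fx}\to\cE_x,\qquad G^n_x=G_xG_{fx}\cdots G_{f^{n-1}x}.
$$
Let $m_0=\lim\frac1n\log\max_x\|G^n_x\|$. For every invariant probability
$\nu$,
$$
\chi(\nu)=\lim\frac1n\int\log\|G^n_x\|\,d\nu\le m_0 .
$$
Put $\Gamma=e^{-m_0}G$. Then $\max_x\|\Gamma^n_x\|=e^{o(n)}$.

\begin{Lemma}\label{L:norm}\quad
\begin{itemize}
\item[{\rm[1]}] There are invariant Lipschitz subbundles
$\cE=Z_0\supset Z_1\supset\dots\supset Z_q=0$ such that each quotient
$Z_k/Z_{k+1}$ has a continuous norm in which $\|\Gamma_x\|\le1$ for all $x$.
\item[{\rm[2]}] If the products $\Gamma^n_x$ are uniformly bounded, then
$\cE$ itself has a Lipschitz norm in which $\|\Gamma_x\|\le1$ for all $x$.
\end{itemize}
\end{Lemma}

\begin{proof}
Embed $\cE$ in a trivial Euclidean bundle. For $\e>0$ and $v\in\cE_x$ let
$$
N_\e(x,v)=\sup_{n\ge0}\ \max_{f^ny=x}e^{-\e n}|\Gamma^n_yv|,\qquad
C_\e=\sup_{x,\,|v|=1}N_\e(x,v)<\infty .
$$
Then $N_\e(y,\Gamma_yv)\le e^\e N_\e(fy,v)$.

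We show that $N_\e/C_\e$ is Lipschitz on the unit ball bundle, uniformly in
$\e$. Let $x$, $x'$ be at a small distance $\delta$. Let $y_k$, $y'_k$ be
corresponding backward orbits, so that
$\dist(y_k,y'_k)\le Ce^{-ck}\delta$. Let $P_k$ be the orthogonal projection
onto $\cE_{y_k}$. For $v'\in\cE_{x'}$ with $|v'|\le1$, put
$v'_k=\Gamma^k_{y'_k}v'$. Then
$$
P_nv'_n-\Gamma^n_{y_n}P_0v'=\sum_{k=1}^n\Gamma^{n-k}_{y_n}
\big(P_kv'_k-\Gamma_{y_k}P_{k-1}v'_{k-1}\big).
$$
Since $|v'_k|\le e^{o(k)}$, the $k$-th bracket is at most $Ce^{-ck/2}\delta$,
and so is $|v'_k-P_kv'_k|$. Also $\|\Gamma^{n-k}\|\le C_\e e^{\e n}$. This
gives the Lipschitz bound $CC_\e$. Under the hypothesis of [2] we can take
$\e=0$, which proves [2].

In general let $N$ be a limit of $N_\e/C_\e$ along a sequence $\e\to0$. It is
a Lipschitz field of seminorms, not identically zero, with
$N(y,\Gamma_yv)\le N(fy,v)$. Let $Z_1(x)$ be its kernel. Then
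$\Gamma_yZ_1(fy)\subset Z_1(y)$. So the set where $\dim Z_1$ is largest is
closed and contains all the preimages of its points. Preimages are dense,
hence this set is $M$. Thus $Z_1$ is a proper continuous invariant
subbundle, and $N$ is a norm on $\cE/Z_1$. By compactness
$N(x,v)\ge c\dist(v,Z_1(x))$, so $Z_1$ is Lipschitz. Now repeat the argument
on $Z_1$ with its own growth rate, which is at most $m_0$.
\end{proof}

For each quotient, consider the set of $x$ such that $\|\Gamma^n_x\|=1$ on
this quotient for all $n$. It is compact and forward invariant. Call the
quotient \emph{critical} if the set is nonempty, and call its minimal
subsets \emph{critical sets}. On a quotient which is not critical,
$\Gamma^n$ decays exponentially. So at least one quotient is critical. Every
invariant probability on a critical set has $\chi=m_0$, and is therefore
maximizing.

\begin{Lemma}\label{L:domin}
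Every critical set $K$ satisfies the hypotheses of
proposition~\ref{P:dom}, for one of finitely many choices of $I$ and of
the weights.
\end{Lemma}

\begin{proof}
If $j=0$ or $j=d$, take $I=\emptyset$. Let $0<j<d$. Give the $p$-th
exterior power of each quotient the norm whose unit ball is the convex
hull of the wedges of unit vectors. Then $\|\bigwedge^p\Gamma_x\|\le1$. If
$\|\bigwedge^p\Gamma^n_x\|<1$ for some $n$ and some $x\in K$, then by
minimality this exterior power decays exponentially on $K$. Let $p_k\ge0$
be the largest $p$ for which this does not happen on $Z_k/Z_{k+1}$. Let
$p_*=\sum p_k\ge1$.

The cocycle $\Gamma$ and its exterior powers are block triangular. So on $K$
we have
$$
\|\Gamma^n\|\le Cn^q,\qquad
\|{\textstyle\bigwedge^{p_*}}\Gamma^n\|\ge c,\qquad
\|{\textstyle\bigwedge^{p_*+1}}\Gamma^n\|\le Ce^{-cn}.
$$
Thus for large $n$ the first $p_*$ singular values of $\Gamma^n$ lie in
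$[n^{-C},n^C]$, and the others are at most $e^{-cn}$.

For $a\le j<b$, the ratio $(s_b/s_a)(Df^n_x)$ is the quotient of a singular
value of $\Gamma^n_x$ by the largest one. So it is either at least $n^{-C}$
or at most $e^{-cn}$. It is continuous in $x$, and it changes by a bounded
factor when $n$ is replaced by $n+1$ or $x$ by $fx$. By minimality, the
same alternative holds for all $x\in K$ and all large $n$.

If $s_{j+1}/s_j$ is exponentially small, take $I=\{j\}$ and
$\sum\gamma_l\chi_l=\chi$. Otherwise there are $l<j<l'$ such that
$s_{l+1},\dots,s_{l'}$ agree up to powers of $n$, and $Df$ is dominated on
$K$ at each element of $I=\{l,l'\}\setminus\{0,d\}$. Since $\chi_k$ is
concave in $k$,
$$
\frac{l'-j}{l'-l}\,\chi_l+\frac{j-l}{l'-l}\,\chi_{l'}-\iota\chi_d
\ \le\ \chi\ \le\ m_0
$$
for all invariant probabilities, with equality for those on $K$. Take the
weights on the left. In each case $\sum_k k\gamma_k=j-\iota d\ne0$.
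\end{proof}

The next proposition contains theorem C.

\begin{Proposition}\label{P:as}
For almost every $t$, the map $f_t$ has a periodic orbit $O$ such that:
\begin{itemize}
\item[{\rm[1]}] $\chi(\nu_O)=m_0$;
\item[{\rm[2]}] the eigenvalues of largest modulus of the product of $G$
along $O$ are one simple real eigenvalue, or one simple conjugate pair
whose argument is an irrational multiple of $\pi$;
\item[{\rm[3]}] $\cE$ has a Lipschitz norm in which $\|G_x\|\le e^{m_0}$ for
all $x$.
\end{itemize}
\end{Proposition}

\begin{proof}
Fix finitely many periodic orbits. Fields which vanish on them change
their return derivatives in arbitrary directions. So, locally, these
matrices depend submersively on finitely many of the $t_i$, and their
joint law is absolutely continuous. Hence, almost surely, different
periodic orbits have different values of $\chi$. Also, on each periodic
orbit the eigenvalues are simple, only conjugate ones have the same
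modulus, and the nonreal ones have arguments which are irrational
multiples of $\pi$. Taking exterior powers gives [2] for every periodic
orbit.

By lemma~\ref{L:domin} and proposition~\ref{P:dom}, almost surely all the
critical sets are periodic orbits. They have $\chi=m_0$, so they are one
and the same orbit $O$. Each critical quotient contributes an eigenvalue
of largest modulus along $O$. By [2] there is only one critical quotient.
Thus $\Gamma^n$ is block triangular with one bounded diagonal block, and the
other diagonal blocks decay exponentially. Such products are uniformly
bounded, so lemma~\ref{L:norm}[2] gives [3].
\end{proof}

\section{Locking the periodic orbit.}\label{LOCK}

\begin{proof}[Proof of theorem B]
Fix $0<\alpha<1$. Let $\mathcal U$ be the set of maps with a
$C^{1+\alpha}$-neighbourhood in which the continuation of one periodic
orbit carries the only maximizing measure. It is open in each of the
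spaces in the statement. By proposition~\ref{P:as} and
proposition~\ref{P:lock} below, every $f_0\in\cF^\infty$ is a $C^r$-limit of
maps in $\mathcal U\cap\cF^r$, for every finite $r\ge10$. Since $\mathcal U$
is open, these maps can be taken smooth. So $\mathcal U\cap\cF^\infty$ is
dense in $\cF^\infty$, which is dense in the other spaces.
\end{proof}

\begin{Proposition}\label{P:lock}
Let $f=f_t$ and $O$ be as in proposition~\ref{P:as}. Then
$f\circ\phi\in\mathcal U$ for diffeomorphisms $\phi$ arbitrarily
$C^\infty$-close to the identity.
\end{Proposition}

\begin{proof}
All operator norms refer to the Lipschitz norm of
proposition~\ref{P:as}[3]. Let $\psi$ be a smooth function on
$\mathbb R^d$, equal to $1$ near $0$ and supported in the ball of radius
$1/2$. In normal charts centred at the points of $O$, put
$$
\phi(x)=x\pm\e\,\psi(x/\rho)\,x ,
$$
with the sign of $\gamma$. Elsewhere let $\phi$ be the identity. We choose
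$\rho$ first, and then $\e$ arbitrarily small. Let $f_1=f\circ\phi$. For this
map $\chi(\nu_O)=m_0+\e'$, where $\e'=\gamma\log(1\pm\e)\ge c\e$.

We have $D\phi(x)=(1\pm\e)\mathrm{Id}+O(\e|x|/\rho)$ and
$|\phi(x)-x|\le C\e|x|$. Since the norm is Lipschitz, the cocycle of $f_1$
satisfies
\begin{equation}\label{E:step}
\log\|G_x\|-m_0-\e'\le
\begin{cases}
C\e\dist(x,O)/\rho&\text{for all }x,\\
-\e'&\text{if }\dist(x,O)\ge\rho/2,
\end{cases}
\end{equation}
with $C$ independent of $\e$ and $\rho$.

Let $g$ be $C^{1+\alpha}$-close to $f_1$. Let $O_g$ be the continuation of
$O$, and let $\Gamma$ now be the cocycle of $g$ divided by
$\exp\chi(\nu_{O_g})$. The bounds \eqref{E:step} hold for
$\log\|\Gamma_x\|$ with an error $o(1)$ as $g\to f_1$. This error must not
accumulate during long stays near $O_g$. We claim that there are
$\rho_1\in(0,\rho)$ and $n_0$ such that, for all $g$ close to $f_1$,
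\begin{equation}\label{E:stay}
\log\|\Gamma^n_x\|\le\e\qquad\text{if $n\ge n_0$ and }
x,\dots,g^{n-1}x\in B(O_g,\rho_1).
\end{equation}

Consider first the powers of the product along one period of $O_g$. In the
complex case, the $k$-th power is
$\cos(k\theta_g)\Pi_g+\sin(k\theta_g)J_g+O(e^{-ck})$. Here $\Pi_g$ is the
leading spectral projection, and $\Pi_g$, $J_g$ are continuous in $g$. For
$g=f_1$ the powers have norm at most $1$, and $\theta_g/\pi$ is irrational.
So $\|\cos\theta\,\Pi_{f_1}+\sin\theta\,J_{f_1}\|\le1$ for every $\theta$. In
the real case, likewise, $\|\Pi_{f_1}\|\le1$. This proves \eqref{E:stay},
with $\e/2$, for $x\in O_g$. For a general $x$ as in \eqref{E:stay}, we
have $\dist(g^kx,O_g)\le C\rho_1e^{-c(n-k)}$. The factors of $\Gamma^n_x$ then
differ from those along $O_g$ by errors of total size $O(\rho_1^\alpha)$. The
products along $O_g$ are uniformly bounded, so \eqref{E:stay} follows for
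small $\rho_1$.

In a fixed neighbourhood of $O$, each iterate of $g$ multiplies the
distance to $O_g$ by a factor between two constants greater than $1$.
Consider a maximal finite run of an orbit in $B(O_g,\rho)$. Use
\eqref{E:stay} on its initial part in $B(O_g,\rho_1)$, if that part has
length at least $n_0$. Use \eqref{E:step} on the remaining steps, whose
number is bounded. The run contributes at most $C\e+o(1)$ to the logarithm
of the norm. It is followed by at least $c\log(1/\rho)$ steps outside
$B(O_g,\rho)$, and each step outside contributes at most $-\e'/2$.

Choose $\rho$ so small that half of this loss exceeds the contribution of
the run. Since $\e'\ge c\e$, this choice does not depend on $\e$. If
$\nu\ne\nu_{O_g}$ is ergodic for $g$, then $\nu(M\setminus B(O_g,\rho))>0$,
and along a typical orbit we obtain
$$
\chi(\nu)\le\chi(\nu_{O_g})
-\tfrac14\,\e'\,\nu\big(M\setminus B(O_g,\rho)\big)<\chi(\nu_{O_g}).
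$$
By the ergodic decomposition, $\nu_{O_g}$ is the only maximizing measure.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} N. E. Barabanov. {\it On the Lyapunov exponent of discrete
inclusions I--III.} Automat. Remote Control {\bf 49} (1988).

\bibitem{BGa} J. Bochi \& E. Garibaldi. {\it Extremal norms for
fiber-bunched cocycles.} J. \'Ec. polytech. Math. {\bf 6} (2019).

\bibitem{BGo} J. Bochi \& N. Gourmelon. {\it Some characterizations of
domination.} Math. Z. {\bf 263} (2009).

\bibitem{BZ} J. Bochi \& Y. Zhang. {\it Ergodic optimization of prevalent
super-continuous functions.} Int. Math. Res. Not. (2016).

\bibitem{Bo} T. Bousch. {\it La condition de Walters.} Ann. Sci. \'Ecole
Norm. Sup. {\bf 34} (2001).

\bibitem{BQ} X. Bressaud \& A. Quas. {\it Rate of approximation of
minimizing measures.} Nonlinearity {\bf 20} (2007).

\bibitem{Ca} J. Cassaigne. {\it Complexit\'e et facteurs sp\'eciaux.}
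Bull. Belg. Math. Soc. {\bf 4} (1997).

\bibitem{Co} G. Contreras. {\it Ground states are generically a periodic
orbit.} Invent. Math. {\bf 205} (2016).

\bibitem{CLT} G. Contreras, A. Lopes \& P. Thieullen. {\it Maximizing
measures for expanding transformations.} arXiv:1307.0533.

\bibitem{DL} D. Damanik \& D. Lenz. {\it A condition of Boshernitzan and
uniform convergence in the multiplicative ergodic theorem.} Duke Math. J.
{\bf 133} (2006).

\bibitem{DHS} F. Durand, B. Host \& C. Skau. {\it Substitutional dynamical
systems, Bratteli diagrams and dimension groups.} Ergodic Theory Dynam.
Systems {\bf 19} (1999).

\bibitem{GS} R. Gao \& W. Shen. {\it Low complexity of optimizing measures
over an expanding circle map.} arXiv:2206.05467.

\bibitem{GSZ} R. Gao, W. Shen \& R. Zhang. {\it Typicality of periodic
optimization over an expanding circle map.} arXiv:2501.10949.

\bibitem{HKL} Z. Hao, I. Koval \& Z. Li. {\it Prevalence of the
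periodicity of maximizing measures.} arXiv:2611.34744.

\bibitem{HLMXZ} W. Huang, Z. Lian, X. Ma, L. Xu \& Y. Zhang. {\it Ergodic
optimization theory for a class of typical maps.} arXiv:1904.01915.

\bibitem{HXY} W. Huang, L. Xu \& D. Yang. {\it Lyapunov optimizing
measures and periodic measures for $C^2$ expanding maps.}
arXiv:2104.04213.

\bibitem{JM} O. Jenkinson \& I. D. Morris. {\it Lyapunov optimizing
measures for $C^1$ expanding maps of the circle.} Ergodic Theory Dynam.
Systems {\bf 28} (2008).

\bibitem{Ka} A. Katok. {\it Lyapunov exponents, entropy and periodic
orbits for diffeomorphisms.} Publ. Math. IH\'ES {\bf 51} (1980).

\bibitem{Mo1} I. D. Morris. {\it Maximizing measures of generic H\"older
functions have zero entropy.} Nonlinearity {\bf 21} (2008).

\bibitem{Mo2} I. D. Morris. {\it A rapidly-converging lower bound for the
joint spectral radius via multiplicative ergodic theory.} Adv. Math.
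{\bf 225} (2010).

\bibitem{Sh} M. Shub. {\it Endomorphisms of compact differentiable
manifolds.} Amer. J. Math. {\bf 91} (1969).

\bibitem{Ts} M. Tsujii. {\it Fat solenoidal attractors.} Nonlinearity
{\bf 14} (2001).

\end{thebibliography}
\end{document}
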